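\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\einf}{\operatorname*{ess\,inf}}
\newcommand{\esup}{\operatorname*{ess\,sup}}
\title{\bf Uniqueness of singular solutions of $p$-Laplace type equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded open subset of $\R^N$, $N\ge2$, let $1<p\le N$, and let $\mu$ be a bounded signed Radon measure in $\Omega$. We consider the problem
\begin{equation}\label{P}
-\dv A(x,\nabla u)=\mu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
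\end{equation}
Here $A$ is measurable in $x$, $A(x,0)=0$, and for some $\Lambda\ge1$
\begin{equation}\label{A}
\begin{aligned}
(A(x,\xi)-A(x,\xi'))\cdot(\xi-\xi')&\ge\Lambda^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|A(x,\xi)-A(x,\xi')|&\le\Lambda(|\xi|+|\xi'|)^{p-2}|\xi-\xi'| .
\end{aligned}
\end{equation}
We call $A$ \emph{homogeneous} if $A(x,\lambda\xi)=\lambda^{p-1}A(x,\xi)$ for $\lambda>0$. The model is the $p$-Laplacian, $A=|\xi|^{p-2}\xi$.

One expects a singular solution to be determined by the strength of its singularity. For the $p$-Laplacian and one interior pole this is a theorem of Kichenassamy and V\'eron \cite{KV}. Borghol and V\'eron \cite{BV} obtained the analogue for a boundary pole when $p=N$; see \cite{LN,Ha} for later work on the boundary theory. When the singularity is spread over an arbitrary set of zero capacity, its strength is a measure, and the question becomes that of uniqueness for \eqref{P}.

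Distributional solutions are not unique, even for linear equations \cite{Se}. The accepted notion is that of \emph{renormalized solution}, due to Dal Maso, Murat, Orsina and Prignet \cite{DMOP} and recalled in Section 4. Such a solution always exists, and nonnegative superharmonic functions are locally of this type \cite{KKT}. Uniqueness is known if $\mu$ does not charge sets of zero capacity \cite{B6,BGO,KX}, for $p=2$ by duality, and for $p=N$ \cite{GIS,DHM}. It is also known under additional hypotheses on the difference of the two solutions \cite{DMOP}. To our knowledge the general case has remained open since \cite{DMOP}, even for the $p$-Laplacian and $\mu\ge0$. Our main result is the following.

\medskip\noindent{\it Assume that
\begin{equation}\label{H}
\text{either $A$ is homogeneous, or $p\le4$.}
\end{equation}
Then for every bounded signed Radon measure $\mu$, problem \eqref{P} has exactly one renormalized solution. Moreover, this solution is a nondecreasing function of $\mu$.}

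\medskip
This covers the $p$-Laplacian for every $p$, and every operator satisfying \eqref{A} in dimensions $N\le4$. Nothing is required of $\partial\Omega$. The result rests on a local statement.

\medskip\noindent{\it Assume \eqref{H}. Let $u$ and $v$ be nonnegative $A$-superharmonic functions in $\Omega$ with the same Riesz measure. If $u\le v$ outside a compact subset of $\Omega$, then $u\le v$ in $\Omega$.}

\medskip
The exponent $4$ cannot be improved, even for a single pole.

\medskip\noindent{\it If $4<p<N$, there is an operator satisfying \eqref{A} in the unit ball for which problem \eqref{P}, with $\mu$ the Dirac mass at the origin, has infinitely many positive renormalized solutions.}

\medskip
Two solutions with the same measure send the same total flux into the singular set. The difficulty is to exclude that one of them sends more flux through the region where it is the larger, and less elsewhere. We show that this region is nearly insulated from its complement at high levels, and that the divergence-free field $A(x,\nabla u)-A(x,\nabla v)$ cannot carry a net flux through such a region. We use neither gradient regularity nor a strong comparison principle. The regularization in Lemma \ref{reg} is a variant of Lipschitz truncation \cite{AF}, which was applied to the case $p=N$ in \cite{DHM}. Lemma \ref{pot} combines the Poincar\'e lemma with Hedberg's splitting \cite{He}. The counterexample uses snowflake curves, as in Whitney's function that is nonconstant on an arc of critical points \cite{Wh}, and their quasiconformal parametrizations (compare \cite{Tu}).

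Section 2 contains estimates for superharmonic functions, and Section 3 the local uniqueness theorem. Section 4 treats the Dirichlet problem with signed data. In Section 5 we construct the counterexample.

\section{Estimates for superharmonic functions}

We write $A(\xi)$ for $A(x,\xi)$, $p'=p/(p-1)$, $T_k(s)=\max(-k,\min(s,k))$, and $[f]_B$ for the mean of $f$ over a ball $B$. The symbol $\approx$ means comparability up to constants. By \eqref{A} and a standard inequality,
\begin{equation}\label{D}
\D(\xi,\xi'):=(A(\xi)-A(\xi'))\cdot(\xi-\xi')\approx(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2\approx\big||\xi|^{\frac{p-2}2}\xi-|\xi'|^{\frac{p-2}2}\xi'\big|^2 .
\end{equation}

A function $u\ge0$, finite a.e., is called \emph{superharmonic} if each $u_t=\min(u,t)$ belongs to $W^{1,p}_{loc}(\Omega)$ and is a weak supersolution of $-\dv A(\nabla u)=0$. We always take the lower semicontinuous representative $u(x)=\operatorname*{ess\,liminf}_{y\to x}u(y)$, and we put $\nabla u=\lim_{t\to\infty}\nabla u_t$. We need two classical estimates \cite{Tr,MZ,HKM} on balls $B$ of radius $r$. The first follows from the weak Harnack and Caccioppoli inequalities. The second is the local boundedness of subsolutions:
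\begin{align}
[u^{p-1}+r^{p-1}|\nabla u|^{p-1}]_B&\le C(\einf_Bu)^{p-1}&&\text{if }2B\subset\Omega,\label{wh}\\
\esup_{2B}\,(c-u)_+&\le C[(c-u)_+]_{4B}&&\text{if }4B\subset\Omega,\ c\in\R .\label{lb}
\end{align}
In particular $A(\nabla u)\in L^1_{loc}$. The nonnegative measure $-\dv A(\nabla u)$ is the \emph{Riesz measure} of $u$.

\begin{lemma}\label{grad}
Let $u$ be superharmonic, $4B\subset\Omega$, and $u(y)\le t$ for some $y\in B$. Then
\[
[|\nabla u|^{p-1}]_B\le C\min\big(t/r,\ [|\nabla u_t|]_{4B}\big)^{p-1}.
\]
\end{lemma}

\begin{proof}
Since $\einf_Bu\le t$, the first bound is \eqref{wh}. Put $c=[u_t]_{4B}$ and $m=\einf_{2B}u=\einf_{2B}u_t$. By \eqref{lb} and the Poincar\'e inequality,
\[
\einf_Bu-m\le([u_t]_B-c)+(c-m)\le Cr[|\nabla u_t|]_{4B}.
\]
Now apply \eqref{wh} to $u-m$ in $2B$.
\end{proof}

Until the end of Section 3, $u$ and $v$ are superharmonic functions with the same Riesz measure. We set
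\[
w=u-v,\quad U=u+v,\quad R=|\nabla u|+|\nabla v|,\quad Z=A(\nabla u)-A(\nabla v),\quad\D=Z\cdot\nabla w .
\]
Thus $Z\in L^1_{loc}$, $\dv Z=0$, and
\begin{equation}\label{Z}
|Z|\le CR^{p-1},\qquad|Z|R\le C\D^{1/2}R^{p/2}.
\end{equation}
We also put
\[
\Sigma_t=\{t<U<2t\},\qquad\chi_t=\min\big((U/t-1)_+,1\big),\qquad\text{so that}\quad\nabla\chi_t=t^{-1}1_{\Sigma_t}\nabla U .
\]
The letter $K$ denotes an arbitrary compact subset of $\Omega$, and $K'\subset\Omega$ its closed $d$-neighbourhood for a small $d>0$. Constants may depend on $u$, $v$, $K$ and on fixed smooth cut-off functions. Expressions such as $R^{p-2}|\nabla w|^2$ are zero where $R=0$.

\begin{lemma}\label{basic}
For $t,k>0$,
\begin{equation}\label{en}
\int_K|\nabla u_t|^p+|\nabla v_t|^p\le Ct,\qquad|K\cap\{U>t\}|=o(t^{1-p})\quad(t\to\infty),
\end{equation}
\begin{equation}\label{strip}
\int_{K\cap\{|u-\lambda v|<k\}}\D(\nabla u,\lambda\nabla v)\le Ck .
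\end{equation}
Here $\lambda=1$, or any $\lambda\in[1/2,4]$ if $A$ is homogeneous.
\end{lemma}

\begin{proof}
Let $\varphi\in W^{1,p}\cap L^\infty$ be supported in $K'$ and vanish a.e.\ on $\{u>t\}$. Let $\zeta_0\in C_c^\infty(\Omega)$ be nonnegative and equal to $1$ on $K'$. Testing the supersolution $u_t$ with $\|\varphi\|_\infty\zeta_0\pm\varphi$ gives
\begin{equation}\label{bd}
\Big|\int A(\nabla u)\cdot\nabla\varphi\Big|=\Big|\int A(\nabla u_t)\cdot\nabla\varphi\Big|\le\|\varphi\|_\infty\int A(\nabla u_t)\cdot\nabla\zeta_0\le C\|\varphi\|_\infty,
\end{equation}
with $C$ independent of $t$. The same holds for $v$. Let $\zeta$ be a cut-off function supported in $K'$ and equal to $1$ on $K$. The choices $\varphi=\zeta(t-u)_+$ and $\varphi=\zeta(t-v)_+$ give the first part of \eqref{en}. The second part holds because $U^{p-1}\in L^1_{loc}$. Finally, apply \eqref{bd} to $u$ and to $v$ with $\varphi=\zeta(1-\chi_t)T_k(u-\lambda v)$. Since $A(\lambda\nabla v)=\lambda^{p-1}A(\nabla v)$, we get
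\[
\int_{\{|u-\lambda v|<k\}}\zeta(1-\chi_t)\D(\nabla u,\lambda\nabla v)\le Ck\Big(1+\int_{K'}R^{p-1}+\frac1t\int_{K'\cap\Sigma_t}R^p\Big)\le Ck .
\]
Letting $t\to\infty$ proves \eqref{strip}.
\end{proof}

Let $\M_t$ be the Hardy--Littlewood maximal function of $1_{K'}(|\nabla u_t|+|\nabla v_t|)$. Then
\begin{equation}\label{M}
\|\M_t\|_p^p\le Ct,\qquad R\le\M_t\quad\text{a.e.\ in }K\cap\{U\le t\}.
\end{equation}
If $B(x,4r)\subset K'$ and $B(x,r)$ meets $\{U\le t\}$, Lemma \ref{grad} gives
\begin{equation}\label{avg}
[|Z|]_{B(x,r)}\le C\min(\M_t(x),t/r)^{p-1}.
\end{equation}
The next two lemmas combine this estimate with $\dv Z=0$.

\begin{lemma}\label{reg}
For all sufficiently large $t$ and all $g\in W^{1,p}$ supported in $K$,
\begin{equation}\label{reg1}
\Big|\int_{\{U\le t\}}Z\cdot\nabla g\Big|\le Ct^{1/p'}\|\nabla g\|_{L^p(\{U>t\})}.
\end{equation}
In particular,
\begin{equation}\label{test}
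\int Z\cdot\nabla\varphi=0
\end{equation}
whenever $\varphi\in W^{1,p}$ has compact support in $\Omega$ and vanishes a.e.\ on some set $\{U>t\}$.
\end{lemma}

\begin{proof}
We have $Z\in L^{p'}(K'\cap\{U\le t\})$. By mollification we may therefore assume that $g$ is smooth and supported in the $d/100$-neighbourhood of $K$. The set $O=\{U>t\}$ is open. Put
\[
\rho(x)=\min\Big(\frac12\dist(x,\R^N\setminus O),\frac d{100}\Big),\qquad G(x)=\frac1{|B_1|}\int_{B_1}g(x+\rho(x)y)\,dy .
\]
The function $\rho$ is $\frac12$-Lipschitz. Hence $G$ is Lipschitz with compact support in $\Omega$, and $\int Z\cdot\nabla G=0$. Moreover $\nabla G=\nabla g$ a.e.\ outside $O$, and $|\nabla G(x)|\le\frac32[|\nabla g|]_{B(x,\rho(x))}$ a.e.\ in $O$.

If $y\in B(x,\rho(x))$, then $y\in O$ and $\frac12\rho(x)\le\rho(y)\le\frac32\rho(x)$. By Fubini's theorem,
\[
\Big|\int_{\Omega\setminus O}Z\cdot\nabla g\Big|\le\int_O|Z||\nabla G|\le C\int_O|\nabla g(y)|\,[|Z|]_{B(y,3\rho(y))}\,dy .
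\]
For large $t$ the measure of $O\cap K'$ is so small that $2\rho(y)=\dist(y,\R^N\setminus O)$ on the support of $g$. Then $B(y,3\rho(y))$ meets $\{U\le t\}$, and $B(y,12\rho(y))\subset K'$. By \eqref{avg}, the last integral is at most $C\int_O|\nabla g|\M_t^{p-1}$. Now \eqref{reg1} follows from \eqref{M}. For \eqref{test}, note that $t$ may be increased freely.
\end{proof}

\begin{lemma}\label{pot}
Let $p>2$, and let $f\in W^{1,p}$ be supported in $K$, with $|f|\le1$. Then
\[
\Big|\int fZ\cdot\nabla\chi_t\Big|\le C\int_{\Sigma_t}\M_{2t}^{p-2}R\,|\nabla f|+Ct^{-1/p'}.
\]
\end{lemma}

\begin{proof}
Let $\phi_r$ be a standard mollifier supported in $B_r$. Put $Z_r=Z*\phi_r$ and $\psi^j_r(y)=y_j\phi_r(y)/r$, so that $\partial_r\phi_r=-\sum_j\partial_j\psi_r^j$. Since $\dv Z=0$, for $0<\rho<r_0=d/4$ we have, near $K$,
\[
Z^i_\rho-Z^i_{r_0}=\sum_j\partial_jB^{ij},\qquad B^{ij}=\int_\rho^{r_0}\big(Z^i*\psi^j_r-Z^j*\psi^i_r\big)\,dr .
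\]
The matrix $B$ is smooth and skew-symmetric. Therefore
\[
\int f(Z_\rho-Z_{r_0})\cdot\nabla\chi_t=-\sum_{i,j}\int B^{ij}\partial_jf\,\partial_i\chi_t .
\]
For $x\in K\cap\Sigma_t$, \eqref{avg} and $p>2$ give
\[
|B(x)|\le C\int_0^\infty\min(\M_{2t}(x),t/r)^{p-1}dr\le Ct\,\M_{2t}(x)^{p-2}.
\]
We also have $|Z_\rho|\le C\M_{2t}^{p-1}\in L^{p'}$ on $K\cap\Sigma_t$, so we may let $\rho\to0$. Finally, $Z_{r_0}$ is bounded on $K$, and $\int_K|\nabla\chi_t|\le Ct^{-1/p'}$ by \eqref{en}.
\end{proof}

\section{The local uniqueness theorem}

Put $h=w/U$. For $0<\epsilon<1/2$ we introduce a slowly varying approximation of the indicator function of $\{w>0\}$:
\[
g_\epsilon=\Phi_\epsilon(h),\qquad
\Phi_\epsilon(h)=\begin{cases}0&\text{if }h\le\epsilon e^{-1/\epsilon},\\1+\epsilon\log(h/\epsilon)&\text{if }\epsilon e^{-1/\epsilon}<h<\epsilon,\\1&\text{if }h\ge\epsilon.\end{cases}
\]
We have $|\nabla g_\epsilon|\le C_\epsilon R/U$. Also $\int_{K\cap\{U>t\}}(R/U)^p<\infty$, by summing \eqref{en} over dyadic levels. Multiplying by $1-\chi_{t'}$ and letting $t'\to\infty$, we see that $g_\epsilon\chi_t\in W^{1,p}_{loc}$ for every $t>0$. Set
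\[
E_\epsilon(t)=t\int_{K\cap\Sigma_t}R^{p-2}|\nabla g_\epsilon|^2 .
\]

\begin{lemma}\label{flat}
We have $\limsup_{t\to\infty}E_\epsilon(t)\le C\epsilon^2$, with $C$ independent of $\epsilon$. If $A$ is homogeneous, then $E_\epsilon(t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1 (The general case).} Let $a=\epsilon e^{-1/\epsilon}$ and $t>1/a$. Let $\zeta$ be a cut-off function supported in $K'$ and equal to $1$ on $K$. Put
\[
\psi=\zeta\,\chi_{t/2}(1-\chi_{2t}),\qquad f(w)=\frac{\min(w_+,1)}{w_++at},\qquad X=\int_{\{w>1\}}\frac{\psi^2\D}{(w+at)^2}.
\]
By \eqref{test} with $\varphi=\psi^2f(w)$,
\[
X=\int_{\{0<w<1\}}\psi^2f'(w)\D+2\int\psi f(w)Z\cdot\nabla\psi .
\]
Both $f$ and $f'$ are at most $1/(at)$, and $\psi=0$ on $\{U\le t/2\}$. The functions $|Z|$ and $\D1_{\{|w|<1\}}$ are integrable on $K'$, the latter by \eqref{strip}. Hence the first term is $o(1/t)$, and so is the part of the second term that contains $\nabla\zeta$.

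The remaining part of $\nabla\psi$ is bounded by $CR/t$ and is supported in $K'\cap\{U\le4t\}$. By \eqref{Z}, \eqref{en} and the Cauchy--Schwarz inequality, it contributes at most $Ca^{-1}t^{-3/2}$ on $\{0<w\le1\}$, and at most $Ct^{-1/2}X^{1/2}$ on $\{w>1\}$. It follows that $\limsup_{t\to\infty}tX\le C$, with $C$ independent of $a$.

On $K\cap\Sigma_t\cap\{h>a\}$ we have $\psi=1$, $w>at>1$, and $|\nabla g_\epsilon|\le\epsilon(|\nabla w|/w+R/t)$. Elsewhere in $\Sigma_t$, $\nabla g_\epsilon=0$ a.e. Thus $E_\epsilon(t)\le C\epsilon^2(tX+1)$.

\emph{Step 2 (The homogeneous case).} On the set $S=K\cap\{U\ge8,\ 0\le h\le1/2\}$ we have $q:=u/v\in[1,3]$ and $v\ge U/4\ge2$. At a point of $S$, the numbers $\lambda$ with $|u-\lambda v|<1$ form an interval of length $2/v$ contained in $[1/2,4]$. For these $\lambda$,
\[
R^{p-2}|\nabla u-q\nabla v|^2\le C\D(\nabla u,\lambda\nabla v)+CR^p/U^2 .
\]
Integrate \eqref{strip}, with $k=1$, over $\lambda\in[1/2,4]$. Since $|\nabla h|\le2|\nabla u-q\nabla v|/U$, we obtain
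\[
\int_SUR^{p-2}|\nabla h|^2\le C+C\int_SR^p/U^3<\infty .
\]
As $|\nabla g_\epsilon|\le C_\epsilon|\nabla h|1_{\{0<h<1/2\}}$, this gives $E_\epsilon(t)\to0$.
\end{proof}

The next theorem says that the equation for $u-v$ may be tested with $\eta T_k((u-v)_+)$, although this function need not have finite energy or a value on the singular set.

\begin{theorem}\label{local}
Assume \eqref{H}. Then for $k>0$ and $0\le\eta\in C_c^\infty(\Omega)$,
\begin{equation}\label{kato}
\int_{\{0<w<k\}}\eta\,\D=-\int T_k(w_+)\,Z\cdot\nabla\eta .
\end{equation}
Consequently
\begin{equation}\label{asy}
\lim_{k\to\infty}\frac1k\int_{\{|w|<k\}}\eta\,\D=0 .
\end{equation}
\end{theorem}

\begin{proof}
We may assume $\eta\le1$. Let $K$ be the support of $\eta$, and let $F_t(g)=\int\eta gZ\cdot\nabla\chi_t$.

\emph{Step 1.} We claim that
\begin{equation}\label{flux}
\limsup_{t\to\infty}|F_t(g_\epsilon)|\le C\epsilon,
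\end{equation}
with $C$ independent of $\epsilon$.

Suppose first that $p\le2$. Apply \eqref{reg1} at the level $2t$ to $\eta g_\epsilon\chi_t$. Since $\|Z\|_{L^{p'}(K\cap\Sigma_t)}\le Ct^{1/p'}$, we find
\[
|F_t(g_\epsilon)|\le Ct^{1/p'}\|\nabla(\eta g_\epsilon)\|_{L^p(\{U>t\})}.
\]
The term containing $\nabla\eta$ tends to zero by \eqref{en}. By H\"older's inequality,
\[
\int_{K\cap\Sigma_t}|\nabla g_\epsilon|^p\le\Big(\frac{E_\epsilon(t)}t\Big)^{p/2}\Big(\int_{K\cap\Sigma_t}R^p\Big)^{1-p/2}\le CE_\epsilon(t)^{p/2}t^{1-p}.
\]
Summing over the levels $2^jt$, $j\ge0$, and using Lemma \ref{flat} gives \eqref{flux}.

Suppose next that $p>2$. We apply Lemma \ref{pot} with $f=\eta g_\epsilon\chi_{t/2}$. The term containing $\nabla\eta$ is at most $Ct^{1/p'}|K\cap\Sigma_t|^{1/p}$, which tends to zero. It remains to estimate
\[
I=\int_{K\cap\Sigma_t}\M_{2t}^{p-2}R\,|\nabla g_\epsilon| .
\]
If $p\le4$, then $R^{4-p}\le\M_{2t}^{4-p}$ on $K\cap\Sigma_t$. By \eqref{M},
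\[
I\le\Big(\frac{E_\epsilon(t)}t\Big)^{1/2}\Big(\int_{K\cap\Sigma_t}\M_{2t}^{2p-4}R^{4-p}\Big)^{1/2}\le CE_\epsilon(t)^{1/2}.
\]
If $A$ is homogeneous, we use instead $|\nabla g_\epsilon|^p\le C_\epsilon(R/t)^{p-2}|\nabla g_\epsilon|^2$ on $\Sigma_t$, and get
\[
I\le\|\M_{2t}\|_p^{p-1}\|\nabla g_\epsilon\|_{L^p(K\cap\Sigma_t)}\le C_\epsilon E_\epsilon(t)^{1/p}.
\]
In both cases \eqref{flux} follows from Lemma \ref{flat}.

\emph{Step 2.} Let $\theta=T_k(w_+)/k$. If $2\epsilon t\ge k$, then $\theta=g_\epsilon$ on $\Sigma_t$ outside the set $\{0<w<2\epsilon t\}$. By \eqref{Z}, \eqref{en} and \eqref{strip},
\[
|F_t(\theta)-F_t(g_\epsilon)|\le\frac Ct\Big(\int_{K\cap\{|w|<2\epsilon t\}}\D\Big)^{1/2}\Big(\int_{K\cap\Sigma_t}R^p\Big)^{1/2}\le C\epsilon^{1/2}.
\]
Since $\epsilon$ is arbitrary, $F_t(\theta)\to0$. Now \eqref{test} with $\varphi=\eta\theta(1-\chi_t)$ reads
\[
\frac1k\int_{\{0<w<k\}}\eta(1-\chi_t)\D+\int\theta(1-\chi_t)Z\cdot\nabla\eta=F_t(\theta).
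\]
Letting $t\to\infty$ proves \eqref{kato}. The same identity holds with $u$ and $v$ exchanged, and $\D=0$ a.e.\ on $\{w=0\}$. Since $T_k(|w|)/k\to0$ a.e., dominated convergence gives \eqref{asy}.
\end{proof}

\begin{corollary}\label{cor}
Assume \eqref{H}. If $u\le v$ outside a compact subset of $\Omega$, then $u\le v$ in $\Omega$.
\end{corollary}

\begin{proof}
Take $\eta=1$ near this compact set in \eqref{kato}. Then $\nabla u=\nabla v$ a.e.\ on $\{w>0\}$. The function $\varphi_t=T_1(w_+)(1-\chi_t)$ has compact support, and $\|\nabla\varphi_t\|_p^p\le Ct^{1-p}$ by \eqref{en}. By the Poincar\'e inequality $\varphi_t\to0$ in $L^p$. Thus $u\le v$ a.e., and hence everywhere for the chosen representatives.
\end{proof}

\section{The Dirichlet problem with measure data}

A measure is \emph{diffuse} if it vanishes on sets of zero $W^{1,p}$-capacity. Write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ is diffuse and $\mu_s^\pm$ are the positive and negative parts of a measure $\mu_s$ carried by a set of zero capacity.

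Following \cite[Definition 2.13]{DMOP}, a measurable function $u$, finite a.e., is a \emph{renormalized solution} of \eqref{P} if $T_k(u)\in W_0^{1,p}(\Omega)$ for all $k>0$, $|\nabla u|^{p-1}\in L^q(\Omega)$ for all $q<N/(N-1)$, and
\begin{equation}\label{ren}
\int A(\nabla u)\cdot\nabla\varphi=\int\varphi\,d\mu_0+\int\varphi^{+\infty}d\mu_s^+-\int\varphi^{-\infty}d\mu_s^- .
\end{equation}
Here $\varphi$ is any function in $W_0^{1,p}\cap L^\infty$ such that, for some $k$, $\varphi=\varphi^{\pm\infty}$ a.e.\ on $\{\pm u>k\}$, where $\varphi^{\pm\infty}\in W^{1,r}\cap L^\infty$ for some $r>N$. Quasicontinuous representatives are used in integrals against diffuse measures. We quote the following facts from \cite[Sections 2--4]{DMOP}.

\begin{itemize}
\item[(F1)] A renormalized solution exists for every $\mu$. It is finite quasi-everywhere.
\item[(F2)] If $u$ is a renormalized solution, then $T_j(u)$ is a weak, hence renormalized, solution with datum $1_{\{|u|<j\}}\mu_0+\lambda_j^+-\lambda_j^-$. The $\lambda_j^\pm$ are nonnegative diffuse measures that converge narrowly to $\mu_s^\pm$ as $j\to\infty$.
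\item[(F3)] Let $u_j$ be renormalized solutions with data $\mu_0+\sigma_j^+-\sigma_j^-$, where $\sigma_j^\pm\ge0$ converge narrowly to $\mu_s^\pm$. Along a subsequence, $u_j\to u$ and $\nabla u_j\to\nabla u$ a.e., and $A(\nabla u_j)\to A(\nabla u)$ in $L^1$, where $u$ is a renormalized solution with datum $\mu$.
\end{itemize}

Testing \eqref{ren} with $T_t(u)$ gives $\int_{\{|u|<t\}}|\nabla u|^p\le Ct$. Testing with $\eta T_t(u_\pm)/t$ gives
\begin{equation}\label{conc}
\lim_{t\to\infty}\frac1t\int_{\{0<\pm u<t\}}\eta\,A(\nabla u)\cdot\nabla u=\int\eta\,d\mu_s^\pm\qquad\text{for }\eta\in C^1(\R^N).
\end{equation}
If $\mu\ge0$, then $u$ is nonnegative and superharmonic, with Riesz measure $\mu$. To see this, test first with $T_k(u_-)$. Then test with $\eta\vartheta(u)$, where $0\le\eta\in C_c^\infty(\Omega)$ and $\vartheta$ decreases linearly from $1$ to $0$ on $[k,k+\epsilon]$, and let $\epsilon\to0$.

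Our first lemma is the usual uniqueness argument, in the form we need.

\begin{lemma}\label{crit}
Let $u,v$ be renormalized solutions with data $\mu,\nu$, and put $w=u-v$. Suppose that
\begin{equation}\label{small}
\lim_{t\to\infty}\frac1t\int_{\{|u|+|v|<t\}}\D(\nabla u,\nabla v)=0 .
\end{equation}
Then for $k>0$ and $0\le\eta\in C^1(\R^N)$,
\begin{equation}\label{kato2}
\int_{\{0<w<k\}}\eta\,\D(\nabla u,\nabla v)+\int T_k(w_+)(A(\nabla u)-A(\nabla v))\cdot\nabla\eta\le k\int\eta\,d(\mu_0-\nu_0)^+ .
\end{equation}
Condition \eqref{small} holds if $\mu$ and $\nu$ are diffuse.
\end{lemma}

\begin{proof}
Define $\chi_t$ as before, with $U=|u|+|v|$. Test both equations with $\eta T_k(w_+)(1-\chi_t)$; the singular parts do not contribute. By \eqref{Z} and the energy bound, the term containing $\nabla\chi_t$ is at most $Ck\big(t^{-1}\int_{\{U<2t\}}\D(\nabla u,\nabla v)\big)^{1/2}$. Let $t\to\infty$. The last assertion follows from \eqref{conc}.
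\end{proof}

\begin{lemma}\label{comp}
Let $u$ be a renormalized solution with datum $\mu$. There is a renormalized solution $z$ with datum $\mu_s^+$ such that, for $0\le\eta\in C_c^\infty(\Omega)$,
\[
\limsup_{k\to\infty}\frac1k\int_{\{|u-z|<k\}}\eta\,\D(\nabla u,\nabla z)\le\int\eta\,d(|\mu_0|+\mu_s^-).
\]
\end{lemma}

\begin{proof}
Let $u_j=T_j(u)$, and let $z_j$ be a renormalized solution with the datum $\lambda_j^+$ of (F2). By (F3), a subsequence of $(z_j)$ converges to a renormalized solution $z$ with datum $\mu_s^+$. The data of $u_j$ and $z_j$ are diffuse, so \eqref{kato2} applies to this pair in both orders:
\[
\int_{\{|u_j-z_j|<k\}}\eta\,\D(\nabla u_j,\nabla z_j)\le k\int\eta\,d(|\mu_0|+\lambda_j^-)+\int T_k(|u_j-z_j|)\,|A(\nabla u_j)-A(\nabla z_j)|\,|\nabla\eta| .
\]
Let $j\to\infty$, using Fatou's lemma on the left. Then divide by $k$ and let $k\to\infty$.
\end{proof}

We can now prove the main result.

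\begin{theorem}\label{main}
Assume \eqref{H}. For every bounded signed Radon measure $\mu$, problem \eqref{P} has exactly one renormalized solution. If $u$ and $v$ are the solutions with data $\mu$ and $\nu$, then
\begin{equation}\label{contr}
\int_{\{0<u-v<k\}}\D(\nabla u,\nabla v)\le k\,(\mu-\nu)^+(\Omega)\qquad\text{for all }k>0 .
\end{equation}
In particular, $\mu\le\nu$ implies $u\le v$ a.e.
\end{theorem}

\begin{proof}
Let first $u,v$ be two renormalized solutions with the same datum $\mu$, and put $U=|u|+|v|$. We shall verify \eqref{small}. Fix $0<\delta<1$. The measures $|\mu_0|$, $\mu_s^+$, $\mu_s^-$ are mutually singular. Hence there are $\eta^\pm\in C_c^\infty(\Omega)$, with values in $[0,1]$, such that
\[
\int(1-\eta^\pm)\,d\mu_s^\pm\le\delta,\qquad\int\eta^\pm\,d(|\mu_0|+\mu_s^\mp)\le\delta .
\]
Let $z$ and $z'$ be the functions that Lemma \ref{comp} associates with $u$ and $v$. They are superharmonic and have the same Riesz measure $\mu_s^+$. Put $L=\delta^{-1/2}$. The constants below do not depend on $\delta$.

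\emph{Step 1.} On the set $G_t=\{U<t,\ z+z'\le Lt\}$, the differences $|u-z|$, $|z-z'|$ and $|z'-v|$ are smaller than $(L+1)t$. By \eqref{D},
\[
\D(\nabla u,\nabla v)\le C\big(\D(\nabla u,\nabla z)+\D(\nabla z,\nabla z')+\D(\nabla z',\nabla v)\big).
\]
We apply Lemma \ref{comp} to the outer terms and \eqref{asy} to the middle one. This gives
\begin{equation}\label{s1}
\limsup_{t\to\infty}\frac1t\int_{G_t}\eta^+\D(\nabla u,\nabla v)\le CL\delta .
\end{equation}

\emph{Step 2.} Let $\psi=\min((z+z')/(Lt),1)$, so that $\|\nabla\psi\|_p\le C(Lt)^{-1/p'}$. Let $\vartheta$ vanish outside $[-2,1]$, equal $1$ at $-1$, and be affine on $[-2,-1]$ and on $[-1,1]$. Testing the equation of $u$ with $\eta^+\psi\,\vartheta(u/t)$ yields
\[
\frac1{2t}\int_{\{|u|<t\}}\eta^+\psi A(\nabla u)\cdot\nabla u\le\frac1t\int_{\{-2t<u<-t\}}\eta^+A(\nabla u)\cdot\nabla u+\delta+\int_{\{|u|<2t\}}|A(\nabla u)|\big(|\nabla\psi|+\psi|\nabla\eta^+|\big).
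\]
By \eqref{conc}, H\"older's inequality and dominated convergence, the upper limit of the right side is at most $3\delta+CL^{-1/p'}$. The same holds for $v$. Now $\psi=1$ on $\{U<t\}\setminus G_t$, and $\D(\nabla u,\nabla v)\le C(|\nabla u|^p+|\nabla v|^p)$. Together with \eqref{s1} this gives
\[
\limsup_{t\to\infty}\frac1t\int_{\{U<t\}}\eta^+\D(\nabla u,\nabla v)\le C\delta^{1/(2p')} .
\]

\emph{Step 3.} The same bound holds with $\eta^-$, by the same argument for $-u$, $-v$ and the operator $-A(x,-\xi)$. With the weight $(1-\eta^+)(1-\eta^-)$, the upper limit is at most $C\delta$ by \eqref{conc}. The sum of these three weights is at least $1$, and $\delta$ is arbitrary. Hence \eqref{small} holds.

By \eqref{kato2} with $\eta=1$, we have $\nabla u=\nabla v$ a.e.\ on $\{u>v\}$. The functions $T_1((u-v)_+)(1-\chi_t)$ belong to $W^{1,p}_0(\Omega)$, and their gradients tend to zero in $L^p$. Therefore $u\le v$. By symmetry $u=v$.

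\emph{Step 4.} Let now $\mu,\nu$ be arbitrary. For a measure $\sigma$, let $P_j\sigma$ be the mollification at scale $1/j$ of its restriction to $\{\dist(\cdot,\partial\Omega)>2/j\}$. Put $\mu_j=\mu_0+P_j\mu_s$ and $\nu_j=\nu_0+P_j\nu_s$. These measures are diffuse, and
\[
(\mu_j-\nu_j)^+(\Omega)\le(\mu_0-\nu_0)^+(\Omega)+(\mu_s-\nu_s)^+(\Omega)=(\mu-\nu)^+(\Omega).
\]
By Lemma \ref{crit}, the corresponding solutions satisfy \eqref{contr}, with the right side written there. By (F3) and uniqueness, along a subsequence they converge a.e., with their gradients, to $u$ and $v$. Fatou's lemma gives \eqref{contr}. The comparison principle follows as in Step 3.
\end{proof}

\noindent\emph{Remark.} Under \eqref{H}, the whole sequence in (F3) converges in measure. So the limit does not depend on how the singular part of $\mu$ is approximated there.

\section{Construction of several fundamental solutions for $p>4$}

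The notation of this section is independent of that of Sections 2--4.

\begin{theorem}\label{ex}
Let $4<p<N$, and let $\Omega$ be the unit ball. There is an operator $A$ satisfying \eqref{A} for which problem \eqref{P}, with $\mu=\delta_0$, has infinitely many positive renormalized solutions.
\end{theorem}

The solutions will be $V+\delta W$ for small $\delta$. Here $V\approx|x|^{-(N-p)/(p-1)}$ near the origin, and $W$ has a singularity of the same order but is odd in $x_N$. The gradient of $V$ will be very small along a sequence of snowflake-like walls, which insulate the two half-balls from each other. We build one wall first.

\begin{lemma}\label{snow}
Let $p>4$. There is $b>1/(p-2)$ with the following property. For each $\lambda\in(0,1]$ there is a piecewise affine, orientation preserving homeomorphism $\Psi=(\Psi_1,\Psi_2)$ of $\R\times[-\frac12,\frac12]$ such that
\begin{itemize}
\item[(i)] $\Psi$ is the identity on the two boundary lines, and maps each square $[i,i+1]\times[-\frac12,\frac12]$, $i\in\mathbb Z$, onto itself;
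\item[(ii)] both singular values of $D\Psi$ are comparable to $(\lambda+|\Psi_2|)^b$, with constants independent of $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
In $Q=[0,1]\times[-\frac12,\frac12]$ consider three \emph{tiles}. The first is $P_0=[0,1]\times[-\frac16,\frac16]$. The other two, $P_\pm$, are the L-shaped corridors of width $\frac13$ that join the middle third of the left side of $Q$ to the middle third of its top or bottom side. Each tile has an entrance, an exit and two walls. Fix orientation preserving piecewise affine homeomorphisms $\pi_i:Q\to P_i$ that map the left and right sides affinely onto the entrance and the exit. We take $\pi_0(s,t)=(s,t/3)$.

Let $M$ be a large odd multiple of $3$, and divide $Q$ into $M^2$ equal squares. In each tile choose a chain of distinct squares, with consecutive ones sharing a side, from the middle of the entrance to the middle of the exit. We require that the chain touch $\partial P_i$ only with its first and last squares, and only at the entrance and the exit. The central chains have $M$ squares. By inserting the same meander into the part $[0,\frac13]\times[-\frac16,\frac16]$ of each of them, we obtain three chains of the same length $L$, with $M^2/100\le L\le M^2$.

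Each square of a chain contains a rotated copy of a tile, scaled by $1/M$, which joins the sides through which the chain enters and leaves. These copies form a corridor that cuts the rest of $P_i$ into two polygons. By the piecewise linear Schoenflies theorem, there is a piecewise affine homeomorphism $\Pi_i:Q\to P_i$ with three properties:
\begin{itemize}
\item it equals $\pi_i$ on the horizontal sides of $Q$;
\item it maps the $L$ squares of the band $|t|\le1/(2L)$ onto the successive copies, by the corresponding rescaled maps $\pi_0,\pi_\pm$;
\item it is affine on each of the three segments into which this band divides a vertical side.
\end{itemize}
Put $\Pi_i^0=\pi_i$. Obtain $\Pi_i^{k+1}$ from $\Pi_i$ by replacing the rescaled maps $\pi_0,\pi_\pm$ in the band with the rescaled maps $\Pi^k_0,\Pi^k_\pm$. All the $\Pi_i^k$ agree with $\pi_i$ on the horizontal sides. For fixed $k$ they all induce the same parametrization of the entrance and the exit. So the pieces fit together, and each $\Pi_i^k$ is a homeomorphism onto $P_i$.

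Where $L^{-l-1}<2|t|<L^{-l}$ with $l<k$, the derivative of $\Pi^k_0$ is $(L/M)^l$ times a matrix from a fixed finite set. The same holds with $l=k$ where $2|t|<L^{-k}$. The singular values are therefore comparable to $(L^{-k}+|t|)^{-b}$, where $b=1-\log M/\log L$. As $M\to\infty$ we have $b\to\frac12$, so $b>1/(p-2)$ for large $M$. Choose $k$ with $L^{-k}\approx\lambda$. Multiply the second component of $\Pi_0^k$ by $3$, extend the map so that it commutes with integer horizontal translations, and let $\Psi$ be its inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Put $a=b(p-2)>1$ and $\gamma=(N-p)/(p-1)$. We work first in the half-strip $S=[0,\infty)\times[-\frac\pi2,\frac\pi2]$, with coordinates $(s,t)$.

\emph{Step 1 (A weight).} For $j\ge1$ let $I_j=[\frac1{j+1},\frac1j]$, let $\ell_j$ be its length, and put $\lambda_j=\ell_j^{2/(a-1)}$. Let $\sigma\in[-\frac12,\frac12]$ be the affine coordinate on $I_j$. Define an even function $m$ by
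\[
m(t)=(\lambda_j+|\sigma|)^a\quad\text{on }I_j,\qquad m(t)=1\quad\text{for }t>1 .
\]
On $[0,\infty)\times I_j$ let $\Psi$ be the map of Lemma \ref{snow} with $\lambda=\lambda_j$, rescaled by $\ell_j$. Let $\Psi$ be the identity for $t\ge1$ and for $t=0$, and extend it to $t<0$ by reflection. This is a Lipschitz homeomorphism of $S$, locally bi-Lipschitz off $\{t=0\}$. It preserves $\{s=0\}$ and moves points by a bounded distance. Moreover
\begin{equation}\label{sv}
\text{the singular values of $D\Psi$ are comparable to }m(\Psi_2)^{1/(p-2)} .
\end{equation}

\emph{Step 2 (An odd solution of a weighted linear equation).} Put
\[
V=e^{\gamma s}-1,\qquad Y^0=(m(t)\cos^{N-2}t,\,0).
\]
We shall find a function $W=Vf$, with $f$ bounded, Lipschitz and odd in $t$, and a bounded divergence-free field $Y$, such that
\begin{equation}\label{lin}
Y=e^{-\gamma s}m(t)\cos^{N-2}t\ \big(b_1W_s,\ b_2W_t\big)\qquad\text{with }b_1\approx1,\ b_2\approx1 .
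\end{equation}

Let $\kappa=\min(\gamma/4,1/2)$ and $\varrho=1-\kappa$, and put
\[
f_j(s)=\varrho^j\big(1+(-1)^j\kappa\sin s\big),\qquad d_j(s)=\varrho^{-j}(f_j-f_{j+1})=\kappa\big(1+(-1)^j(2-\kappa)\sin s\big).
\]
The functions $d_j$ change sign. Let $\beta_j=1$ where $d_j\ge0$. Where $d_j<0$, let $\beta_j$ be the positive constant for which $\int_0^{2\pi}\beta_jd_j=0$. Then $\beta_j\approx1$, and the functions
\[
H_j(s)=\int_0^s\beta_j(r)d_j(r)(1-e^{-\gamma r})\,dr
\]
are uniformly bounded. On $I_j$ put $g_j(t)=1-|2\sigma|^{a+1}$ and $c_j=\big(\int_{I_j}g_j/m\big)^{-1}$. Since $a>1$, we have $c_j^{-1}\approx\ell_j\lambda_j^{1-a}=1/\ell_j$. Hence $|c_jg_j'|\le Cm$.

For $t\in I_j$ define, with a large constant $C_0$,
\begin{align*}
f(s,t)&=f_{j+1}(s)+\varrho^jd_j(s)\,c_j\int_{1/(j+1)}^t\frac{g_j}m,\\
Y(s,t)&=\varrho^j\big(C_0m(t)-c_jg_j'(t)H_j(s),\ c_jg_j(t)H_j'(s)\big).
\end{align*}
For $t>1$ put $f=f_1(s)$ and $Y=(\cos^{N-2}t,0)$. Extend $f$ and $Y_1$ as odd functions of $t$, and $Y_2$ as an even one.

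The component $Y_2$ vanishes at the ends of each $I_j$ and tends to zero uniformly as $t\to0$. So $\dv Y=0$ in $S$. For $t\in I_j$, $f$ is a convex combination of $f_j$ and $f_{j+1}$, with weights independent of $s$. Therefore $f\approx\varrho^j$ and $|f_s|\le\gamma f/2$, which gives $W_s\approx\varrho^je^{\gamma s}$. Also $Y_1\approx\varrho^jm$ if $C_0$ is large, and $Y_2=\beta_je^{-\gamma s}mW_t$. This proves \eqref{lin} on $I_j$; for $t>1$ it is immediate. Finally, $|f_t|\le C\varrho^j\ell_j\lambda_j^{-a}$ on $I_j$. This is bounded, because $\varrho^j$ decays exponentially and the other factors are of polynomial size. Thus $f$ is Lipschitz, and $|\nabla W|\le C|\nabla V|$.

\emph{Step 3 (Transfer to the ball).} Write $x=e^{-\tau}(\omega\cos\theta,\sin\theta)$, with $(\tau,\theta)\in S$ and $\omega\in S^{N-2}$. Let $e_\tau,e_\theta$ be the corresponding unit vectors. We regard $V$ and $W$ as functions of $x$ through $(s,t)=\Psi(\tau,\theta)$. They are locally Lipschitz in $\overline\Omega\setminus\{0\}$ and vanish on $\partial\Omega$. Let $J$ and $Z$ be the vector fields whose components in the frame $(e_\tau,e_\theta)$ are
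\[
e^{(N-1)\tau}\cos^{2-N}\theta\ \operatorname{adj}(D\Psi)\,(Y^0\circ\Psi)\qquad\text{and}\qquad e^{(N-1)\tau}\cos^{2-N}\theta\ \operatorname{adj}(D\Psi)\,(Y\circ\Psi).
\]
The planar fields $\operatorname{adj}(D\Psi)(Y^0\circ\Psi)$ and $\operatorname{adj}(D\Psi)(Y\circ\Psi)$ are bounded and divergence-free. Indeed, their stream functions are those of $Y^0$ and $Y$ composed with $\Psi$. They are horizontal near $\theta=\pm\pi/2$. Their total fluxes across $S$ are $\int m\cos^{N-2}t\,dt>0$ and $\int Y_1\,dt=0$, respectively. Since $dx=e^{-N\tau}\cos^{N-2}\theta\,d\tau\,d\theta\,d\omega$, it follows that
\begin{equation}\label{div}
-\dv J=c_*\delta_0\quad\text{with }c_*>0,\qquad\dv Z=0\qquad\text{in }\Omega .
\end{equation}
From now on gradients are taken in $x$. By \eqref{sv}, $|\nabla V|\approx e^{(\gamma+1)\tau}m(\Psi_2)^{1/(p-2)}$. Using $(\gamma+1)(p-1)=N-1$, together with \eqref{sv} and \eqref{lin}, we get a.e.
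\begin{equation}\label{pt}
\begin{gathered}
J\cdot\nabla V\approx|\nabla V|^p,\qquad|J|\approx|\nabla V|^{p-1},\qquad0<|\nabla W|\le C|\nabla V|,\\
Z\cdot\nabla W\approx|\nabla V|^{p-2}|\nabla W|^2,\qquad|Z|\approx|\nabla V|^{p-2}|\nabla W| .
\end{gathered}
\end{equation}

\emph{Step 4 (The operator).} If two vectors satisfy $y\cdot e\approx|e|^2$ and $|y|\approx|e|$, then the symmetric matrix
\[
\frac{y\otimes y}{y\cdot e}+I-\frac{e\otimes e}{|e|^2}
\]
has eigenvalues comparable to $1$ and maps $e$ to $y$. Put $\xi_0=\nabla V(x)$. By \eqref{pt}, after multiplication by suitable scalars, this formula provides symmetric matrices $G\approx I$ and $B\approx|\xi_0|^{p-2}I$, measurable in $x$, such that
\[
A_0(\xi_0)=J,\quad\text{where }A_0(\xi)=(G\xi\cdot\xi)^{(p-2)/2}G\xi,\qquad\text{and}\qquad B\nabla W=Z .
\]
Given $\epsilon>0$, choose a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on some interval $[0,r_1]$, vanishes on $[\frac12,\infty)$, and satisfies $r|\chi'(r)|\le\epsilon$. Set
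\[
A(x,\xi)=A_0(\xi)+\chi\Big(\frac{|\xi-\xi_0|}{|\xi_0|}\Big)\big(J+B(\xi-\xi_0)-A_0(\xi)\big).
\]
On the support of the correction we have $|\xi|\approx|\xi_0|$, and the last bracket is $O(|\xi_0|^{p-2}|\xi-\xi_0|)$. Hence
\[
D_\xi A=(1-\chi)D_\xi A_0+\chi B+O(\epsilon|\xi|^{p-2}).
\]
For small $\epsilon$, therefore, $|D_\xi A|\le C|\xi|^{p-2}$ and $D_\xi A\,e\cdot e\ge c|\xi|^{p-2}|e|^2$ for all $e\in\R^N$. Integration along segments gives \eqref{A}.

Let $u_\delta=V+\delta W=V(1+\delta f)$. For all sufficiently small $|\delta|$, we have $u_\delta\approx V$ and $A(x,\nabla u_\delta)=J+\delta Z$. By \eqref{div}, $-\dv A(x,\nabla u_\delta)=c_*\delta_0$ in the sense of distributions. The function $u_\delta$ is locally Lipschitz in $\overline\Omega\setminus\{0\}$, vanishes on $\partial\Omega$, and tends to $+\infty$ at the origin. It also satisfies $|\nabla u_\delta|^{p-1}\le C|x|^{1-N}$.

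A test function in \eqref{ren} coincides near the origin with a $W^{1,r}$ function, $r>N$. It is thus the sum of a compactly supported $W^{1,r}$ function and a $W^{1,p}_0$ function that vanishes near the origin. For each of these, \eqref{ren} follows by density. Dividing $A$ by $c_*$ completes the proof.
\end{proof}

\noindent\emph{Remark.} The operator just constructed is only measurable in $x$. We do not know whether uniqueness can fail, for $4<p<N$, for a non-homogeneous operator that does not depend on $x$.

\end{document}
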